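\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\PP{{\bf P}}
\def\EE{{\bf E}}
\def\ZZ{{\bf Z}}
\def\Ai{{\rm Ai}}
\def\cA{{\cal A}}
\def\cC{{\cal C}}
\def\cX{{\cal X}}
\def\cP{{\cal P}}
\def\fS{{\mathfrak S}}
\def\hZ{\widehat Z}

\begin{document}

\title{\bf Noncolliding Brownian Motion at a Facet Edge\\
of the Three-Dimensional Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-dimensional Ising model is considered at a fixed low temperature in a long box of width $2L$, with a magnetic field of order $1/L$ and with boundary conditions that force an interface to descend by a macroscopic height. The interface then ends in a flat facet. We prove that the steps bordering the facet, observed on the scales $L^{1/3}$ across and $L^{2/3}$ along its edge, converge to the infinite noncolliding Brownian motion with the extended Airy kernel. In particular the facet edge converges to the Airy process and has Tracy-Widom fluctuations. This confirms, for a straight facet edge, a prediction of Ferrari, Pr\"ahofer and Spohn which had been verified for the Ising model only at zero temperature. The main tool is an exchange of spins between independent copies of the model. It shows that the full interaction between steps acts as a repulsion, and it replaces the exact solvability which is lost at positive temperature.
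\end{abstract}

\section{INTRODUCTION}

At low temperature a crystal in equilibrium has flat facets, and the rounded surface next to a facet is a staircase of monatomic steps. It is customary in statistical physics to replace these steps by one-dimensional Brownian motions (BMs) which are forbidden to collide \cite{PT79,Fis84}. The replacement makes the problem solvable. The noncolliding BM is a determinantal process, and the infinite system seen at its edge is governed by a spectral projection of an effective Hamiltonian \cite{PS02,Joh03,KT07}. The purpose of this paper is to derive this description from a microscopic model, the nearest-neighbour Ising model on the cubic lattice.

\subsection{Steps on a Crystal Surface and the Airy Kernel}

Let $t$ be the coordinate along the edge of a facet and $x$ the coordinate across it. A single step is like a random walk $x=\gamma(t)$. A weak field charges it for the area which it sweeps, so that after rescaling its weight is $\exp(-\int\gamma\,dt)$ times the law of a BM. Throughout the paper BM has variance $2t$. The corresponding Hamiltonian is $-\partial_x^2+x$. If the steps do nothing more than avoid each other, the Karlin-McGregor formula \cite{KM59} turns them into free fermions filling the negative part of its spectrum. One arrives at the determinantal process with the matrix-kernel
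\begin{equation}
{\cal K}(t,y;s,x)=\begin{cases}
\displaystyle\int_{-\infty}^0e^{(s-t)u}\Ai(y-u)\Ai(x-u)\,du,&t\le s,\\[3mm]
\displaystyle-\int_0^\infty e^{(s-t)u}\Ai(y-u)\Ai(x-u)\,du,&t>s;
\end{cases}
\label{kernel}
\end{equation}
see Sections 5.3 and 6 of \cite{KT07}. Its continuous paths $\cA_1>\cA_2>\cdots$ form the Airy line ensemble \cite{CH14}. The path $\cA_1$ is the Airy process, and $\cA_1(0)$ has the Tracy-Widom distribution \cite{TW94}.

Ferrari and Spohn \cite{FS03} obtained the Airy process for a corner of the Ising crystal at zero temperature, where the model is determinantal. Ferrari, Pr\"ahofer and Spohn \cite{FPS04} solved a free-fermion step model with a straight facet edge, and predicted the same fluctuations for all surface models with short-range interactions. Ferrari and Shlosman \cite{FSh23} formulated the prediction as a conjecture for the Ising model at positive temperature. Results in its support concern effective models: a fixed number of ordered walks with area tilts \cite{IVW18}, the subsequent limit of many walks \cite{FSh23,DS23}, and a slowly growing number of ordered walks \cite{DFW24}. Recent work in neighbouring directions treats arctic boundaries of the six-vertex model \cite{Liao26,SixV26}, the transition to the frozen phase for non-integrable dimers \cite{GMRT26}, and Gaussian fluctuations of Ising interfaces \cite{LL26}. We know of no earlier determination of the law of a facet edge, or of its exponent $1/3$, in the Ising model at positive temperature.

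\subsection{The Ising Meniscus and the Limit Theorem}

Sites are written $(t,x,z)\in(\ZZ/T\ZZ)\times\ZZ\times\ZZ$. We call $(t,x)$ a \emph{column}, $t$ a \emph{row} and $z$ a \emph{layer}. The spins in the \emph{box} $|x|<L$ have the weight
\[
\exp\Big\{\beta\sum_{u\sim v}\sigma_u\sigma_v-\beta\lambda\sum_v\sigma_v\Big\},\qquad\lambda=B/L,
\]
where the first sum is over the bonds meeting the box. Under the boundary condition $(h,h')$, a spin with $x\le-L$ is plus if and only if $z\le h$, and a spin with $x\ge L$ is plus if and only if $z\le h'$. We freeze the spins to plus for $z<-H$ and to minus for $z>H$, and let $H\to\infty$. The resulting law is denoted by $\PP_{h,h'}$. The box is to be thought of as infinitely long; for definiteness $T$ is an arbitrary multiple of $L!$.

We study $\PP=\PP_{N,0}$ with $N$ of order $L$ or larger. The field pushes the $N$ steps towards the left side, where they form a meniscus, and a facet at height $0$ appears on the right. To locate the steps, put $\Lambda=\log L$ and let $R$ be $\Lambda^{40}$ rounded to an even integer. The \emph{block} $(t,x,z)$ consists of the sites $(t,y,z)$, $x-R<y\le x$, which are required to lie in the box. It is \emph{plus} if at least half of its spins are plus. Let $Y_j(t)$ be the smallest $x$ for which the block $(t,x,j)$ is not plus, with $Y_j(t)=L$ if there is none. The position of the $k$-th step is
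\[
X_k(t)=\min_{1\le j\le k}Y_j(t),
\]
interpolated linearly in $t$. We put $X_0=\infty$ and write $m^*$ for the spontaneous magnetization.

\begin{thm}\label{main}
There is $B_0>0$ such that the following holds for $0<B\le B_0$ and $\beta\ge\beta_0(B)$. Let $e^{3\beta}L\le N\le L^2$. There are a constant $D=D(\beta)>0$ and a non-random position $x_*=x_*(L,N,T)$, with $-L+c(\beta,B)L\le x_*\le-L/2$, for which, with
\[
a=\Big(\frac{DL}{4\beta Bm^*}\Big)^{1/3},\qquad b=\frac{2a^2}{D},
\]
the following statements are true as $L\to\infty$.
\begin{description}
\item{\rm(i)} The processes $a^{-1}(X_k(bt)-x_*)$, $k\ge1$, converge jointly in law, uniformly on compact time intervals, to the determinantal process $(\cA_k(t))_{k\ge1}$ with the kernel \eqref{kernel}.
\item{\rm(ii)} Fix $\ell,\delta>0$. Consider the sites with $|t|\le\ell b$, $x_*-\ell a\le x\le L-a$ and $|z|\le L^3$ which satisfy $|x-X_k(t)|\ge\delta a$ for all $k$. With probability tending to one, those at which $\sigma$ differs from the staircase
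\[
\text{plus if and only if}\quad z\le\max\{k:X_k(t)>x\}
\]
form connected sets of diameter less than $R$.
\end{description}
\end{thm}

Part (ii) says that $X_1$ is indeed the edge of the facet and that the $X_k$ separate flat terraces. The constant $D$ is the diffusivity of an isolated step. The point $x_*$ is determined by the free energy of the $N$-th step; see \eqref{xstar}. The temperature is fixed as $L\to\infty$, and the steps in the rounded part are dense.

\subsection{Exchange of Spins and Plan of the Proof}

At positive temperature the steps have overhangs, merge, and interact through the fluctuations of the terraces and of the bulk phases. Cluster expansions give this interaction no definite sign, and they do not describe the rounded part. Our proof never has to describe it. We take an independent flat interface and exchange spins with it on a single random cluster. This moves the first step into a system of its own, and repeating the operation dominates the first $k$ steps by independent random walks. Reflection positivity converts the domination into estimates for local probabilities. The reverse operation inserts a new step and fixes the position of the edge.

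Several ingredients are borrowed. Section 2 rests on the walls of Dobrushin \cite{Dob72}, the aggregates of Holick\'y, Koteck\'y and Zahradn\'\i k \cite{HKZ88}, the positive decorations of \cite{DKS92} and the decomposition of a phase boundary due to Gallavotti \cite{Gal72}; for Ising steps see also \cite{MS95}. Lemmas \ref{cut} and \ref{terrace} adapt the density estimate for minimal surfaces (compare \cite{BIV00}). The exchange is a form of disagreement percolation \cite{vdB93} and of the cluster swapping of Sheffield \cite{She05}. The chessboard estimate comes from \cite{FILS78}. The limit is recognized, up to a random shift, by the characterization theorem of Aggarwal and Huang \cite{AH23}.

The domination is proved in Section 3. In Section 4 we show that every scaling limit is a system of noncolliding BMs, and in Section 5 we identify it. Section 6 lists open problems.

The letters $c$ and $C$ denote positive constants which never depend on $L,N,T$. Those which multiply $\beta$ or $\beta B$ in an exponent, and all those before Section 3.3, are absolute. Later ones may depend on $\beta$, $B$ and on fixed parameters such as $\ell$. We choose first $B_0$ small and then $\beta$ large. ``With high probability'' refers to $L\to\infty$. Besides $R$ we use the scales
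\[
n=\Lambda^{10},\qquad R_0=\Lambda^{20},\qquad r_0=\Lambda^{60},
\]
all rounded to even integers.

\section{INTERFACES AT LOW TEMPERATURE}

\subsection{Aggregates and the Skeleton}

A \emph{face} is a unit square dual to a bond whose two spins differ, and faces are connected if they touch. The infinite component of faces is the interface, and the finite ones are \emph{contours}. We identify the interface with the configuration $\eta$ obtained by erasing all contours.

A contour $\Gamma$ encloses at most $L|\Gamma|$ sites, so flipping them changes the field term by at most $2\beta B|\Gamma|$. Hence in both phases every contour has Pirogov-Sinai activity at most $e^{-3\beta|\Gamma|/2}$. The cluster expansion \cite{KP86,FV17} therefore converges on both sides of the interface, and gives $\eta$ the weight
\begin{equation}
\exp\Big\{-2\beta|\eta|-\kappa\,{\rm vol}(\eta)+\sum_\Delta\Phi(\Delta,\eta)\Big\},\qquad|\Phi(\Delta,\eta)|\le e^{-4\beta-c\beta|\Delta|}.
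\label{weight}
\end{equation}
Here $|\eta|$ and ${\rm vol}(\eta)$ are the numbers of faces and of plus sites in the box, relative to the flat interface at height $h'$. The constant $\kappa=2\beta\lambda(m^*+o(1))$ is the difference of the two bulk free energies. The sum runs over the finite connected sets of sites which meet the box. The term $\Phi(\Delta,\eta)$ depends only on the restriction of $\eta$ to $\Delta$, and vanishes if this is constant. It is invariant under translations in $t$ and $z$ and under reflection of $t$. For $\Delta$ inside the box it equals its \emph{bulk value}, which is defined on the whole lattice by discarding contours wider than the box and is invariant also in $x$. The omitted prefactor is the exponential of an affine function of $(h,h')$. As $H\to\infty$, the joint law of $\eta$ and of finitely many spins converges in total variation. We shall use this to pass to the limit in identities proved at finite $H$.

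Add to $\Phi(\Delta,\eta)$ twice its bound in \eqref{weight}, multiplied by the number of faces of $\eta$ inside $\Delta$. The result $\widetilde\Phi$ is nonnegative, and the addition is compensated by changing $2\beta$ by $O(e^{-4\beta})$. Expanding $\prod_\Delta(1+(e^{\widetilde\Phi}-1))$, we obtain a probability law on interfaces \emph{decorated} by families of sets $\Delta$.

A column is \emph{plain of height} $k$ if over it and its eight neighbours there is no decoration and $\eta$ is plus exactly for $z\le k$. The $*$-connected components of the other columns, together with the faces and decorations over them taken up to vertical translation, are the \emph{aggregates}. The set of columns of an aggregate is its \emph{support}. For a set $Q$ of columns define the \emph{size}
\[
S(Q)=\#\{\text{faces over }Q\}-|Q|+\#\{\text{sites of decorations over }Q\},
\]
where a vertical face is shared equally by its two columns and decorations are counted with multiplicity. Each non-plain column is within distance one of a column of size at least $1/2$.

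As in \cite{Dob72,HKZ88}, decorated interfaces correspond one to one to families of aggregates with non-adjacent supports and the prescribed total drop $h-h'$. The weight is a product of factors $w$ over the aggregates. At most $C^S$ aggregates of size $S$ contain a given column. Such an aggregate changes the volume by at most $2LS$. If it has $S'$ sites of decorations, it follows that
\begin{equation}
w\le\exp\{-2\beta(S-S')-c\beta S'+(C\beta B+C)S\}.
\label{wbound}
\end{equation}
An aggregate which does not wind around $\ZZ/T\ZZ$ contributes nothing to the drop. It has a decoration or at least four extra faces, so that $w\le e^{-4\beta-c\beta S}$.

The family $\fS$ of winding aggregates is called the \emph{skeleton}. Its interface, obtained by deleting all other aggregates, is denoted by $\eta^\circ$. Given $\fS$, the other aggregates form a hard-core gas. Summing over them by a second cluster expansion, we find for $\fS$ the weight
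\begin{equation}
W(\fS)=\Big(\prod w\Big)\exp\Big\{\sum_{K\cap\,{\rm supp}\,\fS\ne\emptyset}\psi(K)\Big\},\qquad|\psi(K)|\le e^{-4\beta-c\beta|K|},
\label{W}
\end{equation}
where $K$ runs over connected sets of columns. Let $\hZ_m$ be the sum of $W$ over the skeletons with drop $m$. The partition function $Z_{h,h'}$ is $\hZ_{h-h'}$ times the exponential of an affine function of $(h,h')$, and $1\le\hZ_0\le1+e^{-c\beta T}$. From now on the words ``plain'' and ``size'' refer to the skeleton when they are applied to columns.

\subsection{Small Excitations}

We recover $\sigma$ from $\eta^\circ$ by inserting the non-winding aggregates, from the outside inwards, and then the contours. Each inserted object changes spins only in a cube whose side is at most $C$ times its size, and the horizontal position of this cube is determined by the object alone. Given $\fS$, the aggregates are stochastically dominated by an independent family in which an object of size $S$ is present with probability $e^{-c\beta S}$. Given $\eta$, the same is true of the contours. The exponential Chebyshev inequality yields the following bounds, conditionally on the skeleton.

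Let $U$ be a union of blocks such that at most $Cd$ of its sites lie over any $d\times d$ square.
\begin{description}
\item{(E1)} The cubes cover more than $|U|/1000$ sites of $U$ with probability at most $e^{-c\beta|U|}$.
\item{(E2)} Take independent systems labelled $i=1,\dots,k$. Count the sites of $U$ at which, for some $i$, the column is plain of height $i$ or $i-1$ in the $i$-th skeleton and $\eta^{(i)}\ne\eta^{\circ(i)}$. This number obeys the same bound, uniformly in $k$.
\end{description}
For (E2) note that such a site in layer $j$ lies over the projected cube of an aggregate of size at least $c|i-j|^{1/2}$, and that $\sum_de^{-c\beta\sqrt d}$ converges.

Call a set of sites \emph{sparse} if it can be covered by cubes in such a way that the cubes met by any lattice path of $R$ sites have total side length at most $R/100$. A sparse set contains at most $R/100$ sites of any block. A union of three sparse sets contains no connected set of diameter $R$, because a chain of touching cubes can be traversed with at most $3d$ steps for a cube of side $d$. Summing over paths, we have:
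\begin{description}
\item{(E3)} With probability $1-e^{-cR}$ the set $\{\sigma\ne\eta^\circ,\ |t|\le L,\ |z|\le2L^3\}$ is sparse.
\end{description}
By the Harris inequality for the dominating families, sparseness for $|z|\le2L^3$ holds on the whole cylinder with probability at least $\exp(-Te^{-cR})$. The same lower bound applies to the event that (E1) and (E2) are respected in every single block with $|z|\le2L^3$.

Finally, $\PP$ lies stochastically between $\PP_{0,0}$ and $\PP_{N,N}$, whose skeletons are empty with probability $1-e^{-c\beta T}$. A face of $\eta$ with $|z|\ge L^3$ forces a $*$-connected path of diameter $|z|/2$, made of plus spins above $N$ or of minus spins below $0$. Hence:
\begin{description}
\item{(E4)} With high probability, in the rows $|t|\le L$ the interface lies in $|z|<L^3$ and has size at most $L^7$.
\end{description}

\subsection{A Single Step as a Random Walk}

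We make the terms $\psi(K)$ in \eqref{W} nonnegative and expand as before. The skeleton is then \emph{dressed} with a family of sets $K$, which are independent given $\fS$ and which add $|K|$ to the size. The weight of a dressed skeleton is a product of local factors.

Suppose that the drop is one. A row $t$ is a \emph{cut row} if no set $K$ meets it and the rows $t-1,t,t+1$ all have size one before dressing. In these rows $\eta^\circ$ is a straight step with last plus site $x$, and $(t,x)$ is a \emph{cut point}. The part between consecutive cut rows is a \emph{piece}. It has a duration $\theta$, a displacement $\xi$ and a size $S$. Pieces can be concatenated freely, subject to the boundary condition. Let $\gamma$ interpolate the cut points of a chain of pieces linearly. The weight of the chain is $\exp\{-\kappa\int(\gamma+L)dt\}$ times a product of factors over the pieces. Away from the sides of the box these factors have translation-invariant bulk values $\widehat w$, and everywhere they are at most $e^{CS}\widehat w$.

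The trivial piece has $\theta=S=1$ and $\widehat w=\exp\{-2\beta+O(e^{-4\beta})\}$. A row which is not a cut row is within distance one of a row of size at least $3/2$. Hence every other piece has $S-\theta\ge cS$, and $\widehat we^{2\beta\theta}\le e^{-c\beta S}$ by \eqref{wbound}. Define the step free energy $\tau$ by $\sum\widehat we^{\tau\theta}=1$. Retaining the trivial piece and the two pieces with a single kink, we see that
\begin{equation}
2\beta-1\le\tau\le2\beta-e^{-2\beta}.
\label{tau}
\end{equation}
A sequence of independent pieces with the law $\widehat we^{\tau\theta}$ will be called a \emph{walk}. The size $S$ has an exponential tail with rate $c\beta$. By time reversal $(\theta,\xi,S)$ and $(\theta,-\xi,S)$ have the same law. As $L\to\infty$ the law converges to the one at zero field, which is aperiodic. We set $D=\lim\EE\xi^2/\EE\theta$. The scales of Theorem \ref{main} satisfy $Db=2a^2$ and $\kappa ab\to1$.

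In the units $a$ and $b$ the walk converges to BM. If $s/b\to\vartheta$ and $y=O(a)$, the walk from $(0,0)$ has a cut point at $(s,y)$ with probability
\begin{equation}
(a\EE\theta)^{-1}\{p_\vartheta(0,y/a)+o(1)\},
\label{llt}
\end{equation}
where $p_\vartheta$ is the heat kernel. Conditioned on this event it converges to a Brownian bridge. These are standard consequences of the local limit theorem; see, e.g., \cite{GI05}.

\subsection{Cutting the Skeleton}

The next lemma concerns $\PP_{N,0}$. A \emph{reference} $\varrho$ for a rectangle $Q$ of columns is either the flat interface at height $k$, or a straight step from $k$ to $k-1$ running through $Q$ parallel to the $t$-axis. Here $0\le k\le n$. Let $u=0$ in the first case, and let $u$ be the number of rows of $Q$ in the second. Write $V(Q)$ for the number of sites over $Q$ at which $\eta^\circ\ne\varrho$. The \emph{rim} of $Q$ consists of the columns within distance three of its boundary, and $\partial(Q)$ is the value of $S+V$ on the rim.

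\begin{lem}\label{cut}
With high probability, for all rectangles $Q\subset\{|t|\le L/2,\ |x|\le L-5\}$ and all references,
\[
S(Q)\le1.05\,u+\Lambda^2(1+\partial(Q)).
\]
\end{lem}

\begin{proof}
Fix $Q$, $\varrho$ and the value $\partial$ of $\partial(Q)$. Let $\fS$ satisfy (E4) and violate the inequality. Replace $\eta^\circ$ by $\varrho$ over $Q$. This adds at most $u+C\partial$ vertical faces. Then delete, in this order, the finite components of faces which have appeared, the decorations which meet $Q$ or a changed site, and the aggregates which do not wind. The result is a skeleton $\fS'$. Let $m$ be $S(Q)$ plus the size of everything deleted outside $Q$. Then $m\ge\Lambda^2(1+\partial)$ and $m-u\ge m/21$.

The old interface had at least $u-C\partial$ extra faces over $Q$. The volume has changed by at most $CL(m+\partial)$, and the support by at most $C(m+\partial)$ columns. By \eqref{weight}--\eqref{W},
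\[
\frac{W(\fS)}{W(\fS')}\le\exp\{-c\beta(m-u)+(C\beta B+C)m+C\beta\partial\}\le e^{-c\beta m+C\beta\partial}.
\]
Every aggregate of $\fS$ winds, and so leaves $Q$. Hence all the deleted non-plain parts are linked, through each other, to one of at most $C\partial$ faces or sites over the rim. By (E4) each of the latter has at most $L^C$ possible positions. So for given $\fS'$ and $m$ there are at most $L^{C(1+\partial)}C^m$ choices of $\fS$. Summation over $m$ bounds the probability by $e^{-\Lambda^2(1+\partial)}$. We finally sum over $\partial$, $Q$ and $\varrho$.
\end{proof}

\section{DOMINATION BY INDEPENDENT WALKS}

\subsection{Exchange of Spins}

Let $h\ge h'$, and let $\sigma'$ and $g'$ be independent with the laws $\PP_{h,j}$ and $\PP_{h',j-1}$. \emph{Mark} each bond independently with probability $e^{-4\beta}$. On the right side of the box the two configurations differ only in layer $j$. Let $\cC$ be the set of sites connected to this layer of the right side by unmarked bonds within $\{\sigma'=+,\ g'=-\}$. Exchange the two configurations on $\cC$, and call the result $(\sigma,g)$.

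\begin{lem}\label{exchange}
On the event that $\cC$ does not reach the left side, the image of the measure $\hZ_{h-j}\hZ_{h'-j+1}\,\PP_{h,j}\otimes\PP_{h',j-1}$ is $\hZ_{h-j+1}\hZ_{h'-j}\,\PP_{h,j-1}\otimes\PP_{h',j}$.
\end{lem}

\begin{proof}
The field term depends only on the sum of the two configurations. So does the joint weight of a bond, unless they disagree at both of its ends. In that case the weight is proportional to $e^{-4\beta}+(1-e^{-4\beta})\chi$, where $\chi=1$ if the difference has the same sign at both ends and $\chi=0$ otherwise. Expand, and call the bond open when the second term is chosen. Exchanging the configurations on an open cluster preserves the weight. For a pair $(\sigma,g)$ with the boundary conditions $(h,j-1)$ and $(h',j)$, we have $\sigma<g$ on the open cluster of the right side and $\sigma\ge g$ on the left side. This cluster therefore never reaches the left side, and the exchange is a bijection onto the stated event. The affine prefactors cancel.
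\end{proof}

In particular $\hZ_{m+1}\hZ_{m-1}\le\hZ_m^2$. Define $\mu$ and $x_*$ by
\begin{equation}
e^{-\mu T}=\hZ_N/\hZ_{N-1},\qquad\mu=\tau+\kappa(x_*+L).
\label{xstar}
\end{equation}
Log-concavity gives
\begin{equation}
\hZ_{N+k}\le e^{-k\mu T}\hZ_N\quad\text{for all }k\ge-N.
\label{concave}
\end{equation}

\begin{lem}\label{position}
We have $\mu\le2\beta+1$ and $e^{-2\beta}/(2\kappa)\le x_*+L\le L/2$.
\end{lem}

\begin{proof}
A vertical cliff along the left side gives $\hZ_m\ge e^{-(2\beta+1)mT-CT}$ for every $m$. By log-concavity $\mu\le2\beta+1$. So $\kappa(x_*+L)\le2$ by \eqref{tau}, which gives the upper bound for large $\beta$.

For the lower bound we count interfaces by the decomposition of \cite{Dob72}, with $x$ now playing the role of the vertical direction. Each line parallel to the $x$-axis with $1\le z\le N$ crosses a face. Write the number of faces in the box as $NT+m$. Only faces in the layers $z\le0$ can make the volume negative, so \eqref{weight} is at most $\exp\{-(2\beta-Ce^{-4\beta})NT-\beta m+C\beta LT\}$. The interface is determined by its walls in this decomposition. Those attached to the two sides contribute a factor $C^T$ to $\sum e^{-\beta m}$. Every other wall is needed only up to translation in $x$, has at most $CNT$ possible positions, and adds at least four to $m$. Hence
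\[
\hZ_N\le\exp\{-(2\beta-Ce^{-4\beta})NT+C\beta LT\}.
\]
Now \eqref{concave} with $k=-N$, the assumption $N\ge e^{3\beta}L$ and \eqref{tau} give $\mu\ge\tau+e^{-2\beta}/2$.
\end{proof}

\subsection{The Chessboard Estimate}

Let $2s\le L$, and cut the cylinder into $q=T/s$ \emph{slabs} of duration $s$. The number $q$ is even. Let $M$ be a bounded real matrix-valued function of the spins in one slab. Let $M_1=M,M_2,\dots,M_q$ be obtained by reflecting successively into the other slabs, with a transposition at each reflection. Then, for every unit vector $f$,
\begin{equation}
\EE\langle f,Mf\rangle\le\big(\EE\,{\rm Tr}\,M_1M_2\cdots M_q\big)^{1/q}.
\label{chess}
\end{equation}
Indeed, at finite $H$ let $\bf T$ be the transfer matrix in the direction $t$. It is positive definite, and we normalize it by ${\rm Tr}\,{\bf T}^T=1$. Let $\bf M$ be the transfer matrix of a slab with $M$ inserted. The left side of \eqref{chess} is ${\rm Tr}[{\bf M}({\bf T}^{T-s}\otimes ff^*)]$, and the right side is the Schatten $q$-norm of $\bf M$. The second factor in the trace has dual norm one, so \eqref{chess} is H\"older's inequality. For an indicator function it is the usual chessboard estimate \cite{FILS78}.

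\subsection{A Pinned Step}

Fix $\vartheta_0$. Let $s$ be even with $R\le s\le\vartheta_0b$, and let $x_*-\Lambda a\le x_0<L$. We use slabs centred at the multiples of $s$, and put
\[
\vartheta=s/b,\qquad\bar x_0=\min(x_0,0),\qquad\rho=\exp\{-\kappa s(\bar x_0-x_*)\}.
\]
Consider the finite measure $\nu=e^{\mu T}\hZ_1\PP_{1,0}$. A dressed skeleton without a cut row has size at least $(1+c)T$. Since $\mu\le2\beta+1$, such skeletons have total $\nu$-mass at most $e^{-c\beta T}$. Any other is a closed chain of pieces, which we open at one of at most $2LT$ points. For a given point, by \eqref{xstar}, the density of $\nu$ with respect to the walk is at most
\begin{equation}
{\bf 1}_{\{\text{the walk closes up in the box at time }T\}}\exp\Big\{-\kappa\int(\gamma-x_*)dt\Big\}\prod e^{CS},
\label{density}
\end{equation}
the product being over the pieces which touch a side. Given a closed chain, the spins have their conditional law. Let $\Xi$ be \eqref{density} times the indicator of the following event: in each row $js$, every block of layer 1 contained in $(x_0-s,x_0]$ has at least $0.49R$ plus spins.

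\begin{lem}\label{single}
For $p=1,2$ we have $\EE\,\Xi^p\le\big(\rho^p\exp\{p^2\vartheta^3/12+o(1)\}\big)^q$.
\end{lem}

\begin{proof}
Let $\varphi$ have period $s$ and equal $t-s/2$ on $(0,s)$. For a closed path, integration by parts gives
\begin{equation}
\exp\Big\{-\kappa\int(\gamma-x_*)dt\Big\}=\rho^q\exp\Big\{\kappa\int\varphi\,d\gamma\Big\}\prod_je^{\kappa s(\bar x_0-\gamma(js))}.
\label{parts}
\end{equation}
Call a piece \emph{large} if $S>R$.

We first deal with the last product. If the piece covering the row $js$ lies to the left of $x_0$, let $d_j$ be its distance from $x_0$, and otherwise let $d_j=0$. Given the chain, (E1) bounds the probability of the event in $\Xi$ by
\begin{equation}
\prod_{j:\,d_j\ge R}e^{-c\beta\min(d_j,s)}.
\label{fake}
\end{equation}
We have $\bar x_0-\gamma(js)\le d_j+C\min(S,L)$, where $S$ is the size of that piece. Since $\kappa\max(d_j,s)\le C\beta B$, half of the exponent in \eqref{fake} compensates $p\kappa sd_j$ when $d_j\ge R$. As $\kappa sR\to0$, what remains of the product is $e^{o(q)}$, times $e^{C\beta BS}$ for each large piece.

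Next we insert a factor $e^{-C'\theta}$ for each piece which starts within distance $CR$ of a side, where $C'$ is a large absolute constant. Large pieces pay for this by a factor $e^{C'S}$. For the other pieces the price is at most $e^{2C's}$ for each interval $[js,(j+1)s)$ in which one of them starts. There are three cases.
\begin{itemize}
\item If $\gamma(js)$ is within $L^{0.9}$ of the right side, we have so far discarded a factor $e^{-\kappa sL/2}\le e^{-\beta Bs/2}$ from \eqref{parts}, which pays.
\item If it is within $L^{0.9}$ of the left side, then by Lemma \ref{position} either $d_j\ge s$, and the other half of \eqref{fake} pays, or the row $js$ meets a piece of size greater than $s$, which pays by a factor $e^{CS}$.
\item Otherwise $\gamma$ moves by at least $L^{0.9}/2$ during the interval. Since $Rs=o(L^{0.9})$, half of this motion is due to large pieces, and again factors $e^{CS}$ pay.
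\end{itemize}

It remains to estimate $\EE\prod e^G$, where a piece starting at time $t$ has
\[
G=p\kappa\xi\bar\varphi+(C\beta B+C)S\,{\bf 1}_{\{S>R\}}+(CS-C'\theta){\bf 1}_{\{\text{it starts near a side}\}},
\]
and $\bar\varphi$ is the mean of $\varphi$ over $[t,t+\theta]$. Note that $|\bar\varphi|\le\min(s,|\varphi(t)|+\theta)$ and $(\kappa s)^3=o(1/s)$. By the symmetry of $\xi$ and the exponential tail of $S$,
\[
\EE\exp\Big\{G-\int_t^{t+\theta}\Big(\frac12p^2\kappa^2D\varphi^2+o(1/s)\Big)\Big\}\le1
\]
for every starting point, if the deterministic term $o(1/s)$ is chosen suitably. The partial products of these exponentials form a supermartingale. We stop it at time $T$, and use $\int_0^s\varphi^2=s^3/12$ and $\kappa^2Db^3\to2$.
\end{proof}

\subsection{Removal of the First Steps}

Call the row $t$ \emph{$k$-regular} if no block $(t,x,j)$ with $j\le k$ and $x>Y_j(t)+6R$ is plus, and if $Y_{j+1}(t)\le Y_j(t)+10R$ for $j<k$. Here and below $j\ge1$. Let $\Pi$ be the event that, in row $0$, all blocks of the layers $1,\dots,k$ contained in $(x_0-s,x_0]$ are plus. It contains the event $\{X_k(0)>x_0\}$.

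Let $\cP$ be a set of $k$-tuples of paths on $[-s/2,s/2]$. Consider $k$ independent walks, started at arbitrary places at times within $R_0$ of $-s/2$. Let $\pi(\cP)$ be the supremum of the probability that they stay within $4R$ of an element of $\cP$.

\begin{prop}\label{dom}
\begin{description}
\item{\rm(i)} For $k=1$ we have $\PP(\Pi)\le\rho\exp\{\vartheta^3/12+o(1)\}$.
\item{\rm(ii)} For $k\le n$ let $A$ be the event that $\Pi$ occurs and that either some row $|t|\le s/2$ is not $k$-regular or $(Y_1,\dots,Y_k)\in\cP$. Then
\[
\PP(A)\le(C\rho)^k\big(\pi(\cP)+e^{-cR_0}\big)^{1/8}.
\]
\end{description}
\end{prop}

\begin{proof}
By \eqref{chess} it suffices to bound the $q$-th root of the probability that the event occurs, with alternating reflections, in all slabs.

{\it Step 1: the exchanges.} Take independent $g_1,\dots,g_k$ with the laws $\PP_{j,j}$. Call them \emph{good} if, in every block of every layer $j\le k$, at most $R/100$ sites have $g_j=-$ and at most $R/100$ sites lie on the plus side of the interface of one of $g_1,\dots,g_{j-1}$. By Section 2.2 this has probability $e^{-o(q)}$, so we may impose it.

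Apply Lemma \ref{exchange} $k$ times. We start from independent configurations $\sigma_k$ and $\sigma^{(j)}$ with the laws $\PP_{N,k}$ and $\PP_{j,j-1}$, and from $k$ independent sets of marks. For $j=k,\dots,1$ the exchange on a set $\cC_j$ transforms $(\sigma_j,\sigma^{(j)})$ into $(\sigma_{j-1},g_j)$, and $\sigma_0=\sigma$. By \eqref{concave}, the law of $(\sigma,g_1,\dots,g_k)$ is bounded by the image of $\PP_{N,k}\otimes\nu^{\otimes k}$, where the $j$-th copy of $\nu$ is lifted to layer $j$. We record three facts.
\begin{description}
\item{(a)} $\sigma$ is obtained from $\sigma_k$ by making the spins in $\bigcup\cC_j$ minus, and $\sigma\le\sigma_j$.
\item{(b)} $g_j$ is obtained from $\sigma^{(j)}$ by making the spins in $\cC_j$ plus.
\item{(c)} $\cC_j$ lies on the minus side of the interface of $\sigma^{(j)}$ and on the plus side of that of $g_j$.
\end{description}
The last one holds because $\cC_j$ is connected to the right side and both configurations are constant on it.

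By (a) and (b), $\sigma^{(j)}\ge\min(\sigma,g_j)$. So each $\sigma^{(j)}$ satisfies the event in the definition of $\Xi$. By Lemma \ref{single}, and since $\rho\ge e^{-C\beta Bs}$, the terms in which some $\sigma^{(j)}$ has no cut row contribute at most $((C\rho)^ke^{-c\beta s})^q$. They can be neglected, and so can the factor $(2LT)^k=e^{o(q)}$. This proves (i). For (ii) we may now assume that each $\sigma^{(j)}$ has a chain $\gamma_j$.

{\it Step 2: the steps follow the walks.} Call a slab \emph{bad} if it meets a piece of size greater than $R_0$, or if it contains a block of a layer $j\le k$ with more than $R/100$ sites of one of the following kinds:
\begin{itemize}
\item $\sigma_k=-$;
\item $\sigma^{(j)}$ or $\sigma^{(j-1)}$ differs from its skeleton;
\item the site is counted in (E2) for the systems $\sigma^{(i)}$;
\item the bond to the site below is marked in the $(j-1)$-th set.
\end{itemize}
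Consider a row $t$ of a slab which is not bad. The supports of all the chains occupy at most $CnR_0=o(R)$ of its columns.

If $x\le\gamma_j(t)-R$, then (a), (c) and goodness show that $\sigma$ is plus on at least $90\%$ of the block $(t,x,j)$. Here the sets $\cC_i$ with $i<j$ are controlled by the $g_i$, and those with $i\ge j$ by the $\sigma^{(i)}$. If $x\ge\gamma_j(t)+2R$, then $\sigma^{(j)}=-$ and $g_j=+$ on $98\%$ of the block. By (b) these sites belong to $\cC_j$, so $\sigma$ is minus there. Thus $|Y_j(t)-\gamma_j(t)|\le3R$, and there is no plus block beyond $Y_j(t)+6R$.

Suppose that $\gamma_{j+1}(t)>\gamma_j(t)+4R$, and take $x$ between $\gamma_j(t)+2R$ and $\gamma_{j+1}(t)-R$. Then $\cC_j$ contains $98\%$ of the block $(t,x,j)$. On the block above it we have $\sigma_j\ge\sigma=+$ at $90\%$ of the sites and $\sigma^{(j)}=-$ at $99\%$, and $99\%$ of the bonds between the two blocks are unmarked. By its definition $\cC_j$ then contains most of the block $(t,x,j+1)$. This contradicts (c) and goodness. Hence the row is $k$-regular.

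{\it Step 3: summation.} By Step 2, each of the $q/2$ unreflected slabs is either bad, or in it the walks stay within $4R$ of an element of $\cP$. Let $F$ denote this event, now under the law of independent walks. By the Markov property at the first cut rows of a slab, $m$ given slabs are all of the second type, without being bad, with probability at most $\pi(\cP)^m$. They are all bad with probability at most $2^qe^{-cR_0m}$. For pieces this follows from the exponential tail of $S$. For blocks we choose one offending block in each slab and apply (E1), (E2) or the independence of the marks; for $\sigma_k$ we first use that $\PP_{N,k}$ dominates $\PP_{k,k}$. Therefore $F$ has probability at most $C^q(\pi(\cP)+e^{-cR_0})^{q/4}$. The Schwarz inequality applied to $\EE[\Xi_1\cdots\Xi_k{\bf 1}_F]$, with Lemma \ref{single} for $p=2$, proves (ii).
\end{proof}

\section{NONCOLLIDING BROWNIAN MOTION AS A SCALING LIMIT}

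\subsection{Tightness}

We give $[-\infty,\infty)$ the topology induced by $x\mapsto e^x$.

\begin{lem}\label{tight}
The rescaled steps are tight as continuous paths in $[-\infty,\infty)$. Every limit point $(\cX_k)$ is stationary. Almost surely each $\cX_k$ is either finite at all times or identically $-\infty$, and the finite paths do not touch each other. Moreover
\begin{equation}
\PP(\cX_1(0)>\alpha)\le\exp(-\tfrac43\alpha^{3/2}),\qquad\alpha>0.
\label{tail}
\end{equation}
\end{lem}

\begin{proof}
Proposition \ref{dom}(i) with $x_0=x_*+\alpha a$ gives the bound $\exp\{-\alpha\vartheta+\vartheta^3/12+o(1)\}$, and we take $\vartheta\to2\sqrt\alpha$. By part (ii), for $1\le|t|\le b$,
\[
\PP\big(X_k(0)>x_*-\ell a,\ |X_k(t)-X_k(0)|>a|t/b|^{1/4}\big)\le Ce^{-c|b/t|^{1/4}}+Ce^{-cR_0}.
\]
Dyadic chaining gives tightness of the rescaled $\max(X_k,x_*-\ell a)$ for every $\ell$. Part (ii), applied to a large oscillation over a slab of any fixed rescaled duration, shows that a path which is finite at one rational time is finite everywhere. Finally, apply it to the set of tuples whose $k$-th and $(k+1)$-th paths are ordered up to $10R$ on the slab and come within $\delta a$ in its middle half. By the invariance principle $\limsup_L\pi(\cP)\to0$ as $\delta\to0$. So finite paths do not touch.
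\end{proof}

\subsection{Flatness of the Terraces}

By the \emph{window} we mean the columns with $|t|\le\ell b$ and $x\ge x_*-\ell a$, for an arbitrary fixed $\ell$. Proposition \ref{dom}(ii) with $s=R$ and $\cP=\emptyset$ shows that, with probability $1-e^{-cR_0}$,
\begin{equation}
\parbox{0.82\textwidth}{if $(t,x)$ is in the window, $k\le n$, and the blocks $(t,x,1),\dots,(t,x,k)$ are plus, then the row $t$ is $k$-regular.}
\label{regular}
\end{equation}
We must also exclude that the rounded part hangs over the facet at a great height.

\begin{lem}\label{high}
With high probability, over the window no block with $n\le z\le2L^3$ is plus, and every block with $-2L^3\le z\le0$ is plus.
\end{lem}

\begin{proof}
The second assertion follows from (E1), since $\PP$ dominates $\PP_{0,0}$. For the first, let $p_z$ be the probability that the block $(0,x,z)$ is plus. Lifting $\PP_{N,0}$ by one layer gives the larger law $\PP_{N+1,1}$, so $p_z$ is non-increasing. By the FKG inequality and \eqref{regular},
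\[
p_n^{\,n}\le p_1\cdots p_n\le\PP(X_n(0)>x_*-2\ell a)+e^{-cR_0}.
\]
We use Proposition \ref{dom}(ii) with $s/b\to1$. The event $X_{n/2}(0)>x_*+\Lambda^2a$ has probability at most $e^{-cn\Lambda^2}$, because of the factor $\rho^{n/2}$. Outside this event, on a regular slab, the paths with indices between $n/2$ and $n$ lie at time $0$ in an interval of length $2\Lambda^2a$, and consecutive ones stay ordered up to $O(R)$.

We estimate the probability of this for independent walks. Except with probability $e^{-c\Lambda^{14}}$, none of them moves by more than $\Lambda^7a$ or has a piece larger than $R_0$. Divide $[0,s/2]$ into $\lfloor\Lambda^2\rfloor$ equal intervals. At the start of each, at least $n/8$ disjoint pairs of consecutive walks are within $C\Lambda^{-3}a$ of each other. This is small compared with the fluctuation $a/\Lambda$ over the interval. By the central limit theorem each such pair, independently, violates the order with probability at least $1/4$. Hence $\pi(\cP)\le e^{-cn\Lambda^2}$.

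We conclude that $p_z\le p_n\le e^{-c\Lambda^2}$ for $z\ge n$, and we sum over the blocks.
\end{proof}

A \emph{run} of height $h$ at $(t,x)$ consists of $R$ plain columns $(t,y)$, $x-R<y\le x$, of height $h$. By (E3), with high probability the blocks over it are plus exactly for $z\le h$. In the window, Lemma \ref{high} and \eqref{regular} then give
\begin{equation}
0\le h<n,\qquad X_{h+1}(t)\le x\le X_h(t)+6R.
\label{run}
\end{equation}

\begin{lem}\label{terrace}
With high probability the following statements hold for rectangles in the window with $x\le L-5$.
\begin{description}
\item{\rm(i)} If a square of radius $r_0$ lies in $\{X_{k+1}(t)+8R<x<X_k(t)-8R\}$, $0\le k<n$, then the columns within $r_0/4$ of its centre are plain of height $k$.
\item{\rm(ii)} Let $Q$ have $u\ge cb$ rows and width at most $Ca$, and lie in $\{X_{k+1}(t)+8R<x<X_{k-1}(t)-8R\}$. Suppose that, within distance $R$ of its left and right sides, the skeleton is plain of height $k$ and $k-1$ respectively. Then the part of the dressed skeleton in $Q$ has a cut row.
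\end{description}
\end{lem}

\begin{proof}
(i) Take the flat reference of height $k$, and let $J$ consist of $R$ consecutive columns of a row of the square. If they are all plain, then $V(J)=0$ by \eqref{run}. Otherwise the layers $1,\dots,n-1$ contribute at most $nR$ to $V(J)$. In any other layer, Lemma \ref{high} and (E3) show that $\eta^\circ$ does not differ from the reference on all of $J$. So if that layer contributes, it has a vertical face over $J$. In all cases
\begin{equation}
V(J)\le CnR\,S(J^+),
\label{poincare}
\end{equation}
where $J^+$ is the neighbourhood of $J$ of radius one.

Let $Q_i$ be the concentric square of radius $r_0-10i$, and $M_i=S(Q_i)+V(Q_i)$. Then $\partial(Q_i)\le M_{i-1}-M_{i+1}$. With $G=CnR\Lambda^2$, Lemma \ref{cut} and \eqref{poincare} give $M_{i+1}\le G(1+M_{i-1}-M_{i+1})$, that is,
\[
M_{i+1}-G\le\frac G{1+G}(M_{i-1}-G).
\]
Since $M_0\le L^C$ and $G\Lambda=o(r_0)$, the square of radius $r_0/2$ has size at most $G+1$. A winding aggregate coming within $r_0/4$ of the centre would give it size at least $cr_0$. So there is none, and the height is $k$ by \eqref{run}.

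(ii) Take a straight step in the middle of $Q$ as the reference. Let $Q_i$ be obtained by removing $10i$ rows at each end, and $S_i=S(Q_i)$. Runs in $Q$ have height $k$ or $k-1$, so \eqref{poincare} holds with an additional term $R$. Hence $\partial(Q_i)\le Ca+CnR(S_{i-1}-S_{i+1})$. Lemma \ref{cut} gives
\[
S_{i+1}\le1.05u+C\Lambda^2a+G(S_{i-1}-S_{i+1}).
\]
The same iteration yields $S_{r_0}\le(1.05+o(1))u$. Each row has size either one or at least $3/2$. So at most $(0.3+o(1))u$ rows fail to be cut rows before dressing. Given the skeleton, the sets $K$ are independent. Those attached to it in $Q_{r_0}$ have mean total size at most $Ce^{-4\beta}u$, and cover $u/10$ rows with probability at most $e^{-cu}$. With high probability no set $K$ meeting the window has diameter $R$. A cut row therefore remains.
\end{proof}

\subsection{The Brownian Gibbs Property}

By a \emph{tilted bridge} we mean a Brownian bridge $\omega$ reweighted by $\exp(-\int\omega\,dt)$.

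\begin{prop}\label{gibbs}
Let $(\cX_j)$ be a limit point, $k\ge1$ and $t_1<t_2$. Condition on all the paths, except for $\cX_1,\dots,\cX_k$ on $(t_1,t_2)$. On the event that $\cX_k$ is finite, these $k$ paths are independent tilted bridges conditioned not to collide with each other or with $\cX_{k+1}$.
\end{prop}

\begin{proof}
Let $U_1,\dots,U_k$ be tubes over $[t_1,t_2]$, bounded by piecewise linear graphs, with disjoint closures, and ordered from right to left. Let $E$ be the event that $\cX_j$ stays in $U_j$ for $j\le k$ and that $\cX_{k+1}$ stays to the left of $U_k$. We take the tubes from a countable dense family for which the boundary of $E$ has probability zero.

Fix a small $\delta>0$, and return to the lattice scale. Let $E_L$ be the following event for the dressed skeleton. Within distance $R$ of the left and right sides of each $U_j$ it is plain, of height $j$ and $j-1$ respectively, and meets no set $K$. Moreover its part in $U_j$ has a cut row among the first $\delta b$ rows and among the last $\delta b$ rows. By Lemmas \ref{tight} and \ref{terrace} in one direction, and by \eqref{run} in the other, $E_L$ agrees with the event $E$ for the rescaled steps, up to probability $o(1)$.

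On $E_L$, condition on everything except the chains between the first and the last cut row in each tube. These chains may be replaced by any others which have the same end points and keep away from the plain strips. The result is again a dressed skeleton in $E_L$, with the same first and last cut rows. The weight is a product of local factors. So the chains are exactly independent bridges of the walk, weighted by $\exp(-\kappa\int\gamma\,dt)$ and conditioned to stay in their tubes. By Section 2.3 and $\kappa ab\to1$, they converge to tilted bridges conditioned in the same way.

By Lemma \ref{terrace}(i) the $j$-th chain is within $o(a)$ of $X_j$. By the same lemma, \eqref{run} and the strict order of the limit, $X_j(t)$ is within $o(a)$ of the rightmost run of height at least $j$, as long as it is in the window. Thus the paths on which we condition in the proposition are determined, up to $o(1)$, by the part of the skeleton which was kept fixed. Let $L\to\infty$ and then $\delta\to0$. We find that on each product of tubes avoiding $\cX_{k+1}$, the conditional law in question is a constant multiple of the law of independent tilted bridges.

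These products form an open cover of the set of noncolliding $k$-tuples with the given end points. That set is convex, hence connected, and the bridge law has full support. So the constant is the same for all of them. By Lemma \ref{tight} the conditional law is carried by this set.
\end{proof}

\section{IDENTIFICATION OF THE DETERMINANTAL PROCESS}

\subsection{The Limit up to a Random Shift}

We use Theorem 2.9 of Aggarwal and Huang \cite{AH23}, which in our normalization reads as follows. Let ${\cal L}_1>{\cal L}_2>\cdots$ be infinitely many continuous real paths on the line, with the property of Proposition \ref{gibbs} for ordinary Brownian bridges. Suppose that for each $\delta>0$ there is $C_\delta$ such that $\PP(|{\cal L}_1(t)+t^2|\le\delta t^2+C_\delta)\ge1-\delta$ for every $t$. Then, in law,
\[
{\cal L}_k(t)=\cA_k(t)-t^2+vt+\zeta,
\]
where the random pair $(v,\zeta)$ is independent of $(\cA_k)$.

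Let $(\cX_k)$ be a limit point. Suppose that with positive probability exactly $m$ paths are finite, $1\le m<\infty$. On this event their mean $\bar\cX$ is not affected by the noncolliding condition. So $\bar\cX(0)-(\bar\cX(-t)+\bar\cX(t))/2$ is Gaussian with mean $-t^2$ and variance $t/m$. This contradicts stationarity as $t\to\infty$.

Hence either no path is finite or all are. On the latter event the Cameron-Martin formula and stationarity show that ${\cal L}_k(t)=\cX_k(t)-t^2$ satisfies the assumptions above, and stationarity also forces $v=0$. Thus
\begin{equation}
\cX_k=\cA_k+\zeta,\qquad\zeta\in[-\infty,\infty)\text{ independent of }(\cA_k).
\label{shift}
\end{equation}
The Tracy-Widom tail is $\log\PP(\cA_1(0)>\alpha)=-\frac43\alpha^{3/2}+O(\log\alpha)$. Comparison with \eqref{tail} shows that $\zeta\le0$ almost surely. It remains to prove that $\zeta\ge0$. If it were not so, there would be room for one more step, in contradiction with \eqref{concave}.

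\subsection{Insertion of a Step}

For a continuous $g:[0,\vartheta]\to[-\infty,\infty)$ define
\[
I_\vartheta^\alpha(g)=\int_\alpha^{\alpha+1}\!\!\int_\alpha^{\alpha+1}p_\vartheta(x,y)\,\EE_{x,y}\Big[e^{-\int_0^\vartheta\omega\,dt};\ \omega>g\Big]\,dx\,dy,
\]
where $\omega$ is a Brownian bridge from $x$ to $y$. This is a bounded, decreasing and continuous function of $g$.

\begin{lem}\label{insert}
For every limit point, and all $\alpha$ and $\vartheta$, we have $\EE\,I_\vartheta^\alpha(\cX_1)\le2$.
\end{lem}

\begin{proof}
Fix a large $\ell$ and a small $\delta$, and let $s/b\to\vartheta$. Put $X^+=\max(X_1,x_*-\ell a)$. Let $E$ be the event that the sites at which $\sigma$ differs from the flat interface at height $0$ form a sparse set in the region
\[
\{0\le t\le s\}\cap\Big(\{X^+(t)+\delta a\le x\le x_*+\ell a,\ |z|\le2L^3\}\cup\{L^3\le|z|\le2L^3\}\Big).
\]
This event depends only on the spins of the slab. It has high probability, by Lemmas \ref{tight} and \ref{terrace}(i) together with (E3) and (E4).

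Call a chain \emph{allowed} if its pieces have size at most $R_0$ and $X^++3\delta a\le\gamma\le x_*+\ell a$. Let $M(x,y)$ be ${\bf 1}_E\,e^{\mu s}$ times the total weight of the allowed chains from $(0,x)$ to $(s,y)$. Then $\EE\,{\rm Tr}\,M_1\cdots M_q$ is at most the mass, under $e^{\mu T}\hZ_1\,\PP_{N,0}\otimes\PP_{0,-1}$, of the pairs $(\sigma,g')$ for which $E$ holds in every slab and the skeleton of $g'$ is an allowed closed chain. By Section 2.2 we lose only a factor $e^{-o(q)}$ if we also require that $g'$ differ from its skeleton on a sparse set in $|z|\le2L^3$.

For such a pair no path of disagreement joins the two sides of the box. Indeed, it would have to cross the region $L^3\le|z|\le2L^3$, or else the band $\gamma(t)-2\delta a\le x\le\gamma(t)-\delta a$ within $|z|\le2L^3$. In two consecutive slabs the disagreements in these regions lie in a union of three sparse sets. Lemma \ref{exchange} and \eqref{concave} now give
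\[
\EE\,{\rm Tr}\,M_1\cdots M_q\le e^{o(q)}e^{\mu T}\hZ_{N+1}\hZ_0/\hZ_N\le e^{o(q)}.
\]
By \eqref{chess}, $\EE\langle f,Mf\rangle\le1+o(1)$ for every unit vector $f$.

Take for $f$ the normalized indicator of $x_*+a[\alpha,\alpha+1]$. By \eqref{xstar}, \eqref{llt} and Fatou's lemma, the lower limit of $\EE\theta\cdot\EE\langle f,Mf\rangle$ is at least the part of $\EE I_\vartheta^\alpha(\cX_1)$ which comes from bridges with $\max(\cX_1,-\ell)+3\delta<\omega<\ell$. Since $\EE\theta\le2$, the lemma follows as $\delta\to0$ and $\ell\to\infty$.
\end{proof}

The last lemma concerns only the determinantal process. It says that a path can be added on top of it at no exponential cost.

\begin{lem}\label{airy}
For every $\delta>0$ there are $\alpha$ and $c>0$ such that $\EE\,I_\vartheta^\alpha(\cA_1)\ge ce^{-\delta\vartheta}$ for all $\vartheta>0$.
\end{lem}

\begin{proof}
Let $-\omega_1>-\omega_2>\cdots$ be the zeros of $\Ai$. On $(-\omega_m,\infty)$ the Dirichlet operator $-\partial_x^2+x$ has the eigenvalues $e_j=\omega_j-\omega_m$ and the normalized eigenfunctions $\phi_j=\Ai(\cdot-e_j)/|\Ai'(-\omega_j)|$. Let $\Omega$ be the Slater determinant of $\phi_1,\dots,\phi_m$, taken positive and of unit norm on the Weyl chamber. It is the ground state of a stationary system of $m$ noncolliding paths. As $m\to\infty$ the top path $\cA_1^{(m)}$ converges in law to $\cA_1$, uniformly on compact sets \cite{FSh23,DS23}.

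Let $f={\bf 1}_{[\alpha,\alpha+1]}$. On the chamber $x_0>x_1>\cdots>x_m$ put
\[
F=f(x_0)\Omega(x_1,\dots,x_m),\qquad F'=\sum_{i=0}^m(-1)^if(x_i)\,\Omega(\{x_j\}_{j\ne i}).
\]
Let ${\cal H}$ be the Dirichlet Hamiltonian of $m+1$ particles in this chamber, minus $e_1+\cdots+e_m$. The Feynman-Kac formula gives
\[
\EE\,I_\vartheta^\alpha(\cA_1^{(m)})=\langle F,e^{-\vartheta{\cal H}}F\rangle\ge e^{-\delta\vartheta}\|P_\delta F\|^2,
\]
where $P_\delta$ is the spectral projection of $\cal H$ onto $[0,\delta]$.

The function $F'$ is the Slater determinant with the additional row $f$. Since $\omega_{j+1}-\omega_j\sim\Ai'(-\omega_j)^{-2}$,
\[
\|P_\delta F'\|^2=\sum_{0<e_j\le\delta}\langle f,\phi_j\rangle^2\longrightarrow\int_0^\delta\Big(\int_\alpha^{\alpha+1}\Ai(x-u)\,dx\Big)^2du.
\]
For large $\alpha$ this limit is at least $\exp(-\frac43\alpha^{3/2}+\delta\sqrt\alpha)$.

On the other hand $F'-F$ is the sum of the terms with $i\ge1$. If the $i$-th of them is nonzero, then the number of nonzero ones is at most the number of points of $\{x_j\}_{j\ne i}$ in $[\alpha,\infty)$. By the Schwarz inequality,
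\[
\|F-F'\|^2\le\sum_{j\le m}\int_\alpha^\infty\phi_j^2\,dx\longrightarrow\int_\alpha^\infty{\cal K}(0,x;0,x)\,dx\le Ce^{-\frac43\alpha^{3/2}}.
\]
So for a large fixed $\alpha$ we have $\liminf_m\|P_\delta F\|>0$, and we let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $I_\vartheta^{\alpha-2\delta}(g-2\delta)=e^{2\delta\vartheta}I_\vartheta^\alpha(g)$. By \eqref{shift} and the last two lemmas,
\[
2\ge\EE\,I_\vartheta^{\alpha-2\delta}(\cX_1)\ge\PP(\zeta\le-2\delta)\,ce^{\delta\vartheta}\quad\text{for all }\vartheta.
\]
Hence $\zeta\ge0$, and so $\zeta=0$. Every limit point is therefore the Airy line ensemble, which proves (i). The bounds on $x_*$ are those of Lemma \ref{position}.

By (i), the number of steps which enter the window is tight, and so are their rescaled moduli of continuity. So Lemma \ref{terrace}(i) applies, with high probability, to every column considered in (ii). There $\eta^\circ$ is the staircase, and (E3) completes the proof.
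\end{proof}

\section{CONCLUDING REMARKS}

We close with some problems which the present method leaves open.
\begin{description}
\item{(1)} Our facet edge is straight and parallel to a lattice axis, as in the step model of \cite{FPS04}. The conjecture of \cite{FSh23} is stated for a droplet in a cube, whose facets have curved edges, and that case is not settled here. The exchange of Lemma \ref{exchange} remains available. What is missing is a substitute for \eqref{chess}, which needs translation and reflection invariance along the edge.
\item{(2)} The estimates of Section 3 use that the temperature is low only through the description of flat interfaces and of a single step. It is natural to expect Theorem \ref{main} at all temperatures below the roughening transition.
\item{(3)} The paths $\cA_k$ of large index look locally like the determinantal process with the extended sine kernel. The same process should describe the Ising steps at all distances from the facet between $L^{1/3}$ and $L$. A proof would require a version of Proposition \ref{dom} for a power of $L$ of steps, with a constant that is sharp.
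\end{description}

\end{document}
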